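\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[hmargin=3cm,vmargin=2.9cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\VV}{\mathcal V}
\newcommand{\EE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fD}{\mathfrak D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{Rational lines on cubic hypersurfaces in 22 variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

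\begin{abstract}
We prove that every cubic hypersurface of dimension at least $20$ over a number field $K$, whatever its singularities, contains a $K$-rational line. Brandes, Dietmann and Leep needed dimension $33$, or $29$ when $K=\Q$. The proof combines a descent for lines through quadratic extensions, a bound for the singular locus of a cubic without lines, and a ten variable theorem over number fields for cubics that are singular at most along a curve.
\end{abstract}

\maketitle

\section{Introduction}

It goes back to Birch \cite{Bir} that a cubic form over a number field $K$ vanishes on a $K$-rational projective line once its number of variables $n$ is large. Wooley \cite[Theorem 2(b)]{W} showed that $n\ge37$ suffices, and Brandes and Dietmann \cite{BD} obtained $n\ge31$ for non-singular forms over $\Q$. For arbitrary forms, Brandes, Dietmann and Leep \cite[Theorem 2]{BDL} reached $n\ge35$ in general, $n\ge33$ over imaginary quadratic fields and $n\ge31$ over $\Q$. They also noted that their method cannot go below $23$. Browning, Chan and Rome \cite[Theorem 1.4]{BCR} have recently attained $n\ge23$ for non-singular forms. In this paper we pass that limit with no hypothesis on the form or the field.

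\begin{theorem}\label{main}
Let $K$ be a number field and let $C\in K[X_1,\ldots,X_n]$ be a cubic form. If $n\ge22$, then $C$ vanishes on a $K$-rational projective line.
\end{theorem}

We do not determine the optimal bound. It is at least $12$ for every $K$, as we explain in the last section.

The starting point is Wooley's. The lines through a point of the hypersurface are the common zeros of a quadratic and a cubic form in $n-2$ variables, and one solves the cubic on a linear space on which the quadratic form vanishes. For $n=22$ this space has dimension ten, and two difficulties arise.

The first is that the resulting form in ten variables may be singular for every choice of the space. Non-singular forms in ten variables have zeros over every number field, by Browning and Vishe \cite{BV}. Bonolis, Browning, Glas and Wang \cite{BBGW} have removed the non-singularity hypothesis over $\Q$, but our space is in general defined only over an extension, even when $K=\Q$. We show that a cubic without lines cannot be very singular (Lemma \ref{twelve}), so that the following result is enough.

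\begin{theorem}\label{ten}
Let $K$ be a number field and let $F\in K[X_1,\ldots,X_{10}]$ be a cubic form whose singular locus in $\PP^9$ has dimension at most one. Then $F$ has a non-trivial zero over $K$.
\end{theorem}

The second difficulty is that a quadratic form in $20$ variables need not vanish on a ten-dimensional space over any quadratic extension \cite[Section 5]{BDL}. The next result allows us to use a tower of such extensions.

\begin{theorem}\label{descent}
Let $L\mid K$ be a quadratic extension of number fields and let $C$ be a cubic form over $K$ in $n\ge22$ variables. If $C$ vanishes on an $L$-rational line, then it vanishes on a $K$-rational line.
\end{theorem}

Several ideas in the proof come from \cite{BBGW}: the use of Kempf's theorem, the stratification of the frequencies, the second moment argument on linear strata, and the geometric sieve. Our treatment of square-full moduli adapts work of Heath-Brown \cite{HB10,HB14}. The use of Kleiman's theorem to choose the linear space is due to \cite[Lemma 3.2]{BCR}.

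\section{Notation and preliminaries}

All fields of definition are subfields of $\Qb$. Unless projective space is mentioned, varieties are affine and are taken over $\Qb$, so that a projective line is a vector space of dimension two. A form is \emph{anisotropic} over a field if it has no non-trivial zero there. We use repeatedly the theorem of Pleasants \cite{P} that no cubic form in $16$ or more variables is anisotropic over a number field.

For a cubic form $C$ in $n$ variables, let $\Phi$ be the symmetric trilinear form with $C(x)=\Phi(x,x,x)$, and let $M(x)$ be the Hessian matrix. Thus $\nabla C(x)=3\Phi(x,x,\cdot)$ and $M(x)=6\Phi(x,\cdot,\cdot)$. We put
\[
\Sigma=\{x:\nabla C(x)=0\},\qquad \sigma(C)=\dim\Sigma .
\]
The hypothesis of Theorem \ref{ten} is $\sigma(F)\le2$. The first lemma goes back to Davenport \cite{Dav}; see also \cite[Section 3]{BBGW}.

\begin{lemma}\label{rank}
Suppose that the rank of $M$ on a variety attains its maximum at $x$, and let $T$ be the tangent space there. Then $\Phi(u,v,t)=0$ for all $u,v\in\ker M(x)$ and $t\in T$.
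\end{lemma}

\begin{proof}
Choose a basis in which $M(x)$ consists of an invertible block bordered by zeros. A minor formed from this block and one further row $i$ and column $j$ vanishes on the variety. Its derivative at $x$ in the direction $t$ is a non-zero multiple of $M(t)_{ij}$.
\end{proof}

We call $C$ \emph{semistable} if $w_1+\cdots+w_n\ge0$ for every basis $e_1,\ldots,e_n$ of $\Qb^n$ and all integer weights $w_i$ such that $\Phi(e_i,e_j,e_l)=0$ whenever $w_i+w_j+w_l<0$.

\begin{lemma}\label{kempf}
Let $C$ be defined over a field $k$. If $C$ is anisotropic over $k$, or if $n\ge18$ and $C$ vanishes on no $k$-rational line, then $C$ is semistable.
\end{lemma}

\begin{proof}
Suppose that the weights $w_i$ violate the definition. Then the weights $nw_i-\sum_jw_j$ define a one-parameter subgroup of $\mathrm{SL}_n$ which drives $C$ to $0$. By Kempf \cite[Corollary 4.3]{Kem} there is such a subgroup defined over $k$. Hence there are a basis $e_i$ of $k^n$ and new weights $w_1\le\cdots\le w_n$ of sum zero such that $\Phi(e_i,e_j,e_l)=0$ whenever $w_i+w_j+w_l\le0$. In particular $C(e_1)=0$, which settles the first case.

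If $w_2\le0$, then $C$ vanishes on $\langle e_1,e_2\rangle$. Otherwise $w_1+w_{n-1}+w_n\le0$, so $\Phi(e_1,e_j,e_l)=0$ for all $j,l<n$. When $n\ge18$ there is a non-trivial $k$-rational zero $y\in\langle e_2,\ldots,e_{n-1}\rangle$, and $C$ vanishes on $\langle e_1,y\rangle$.
\end{proof}

\begin{lemma}\label{flag}
Let $C$ be semistable.
\begin{itemize}
\item[(a)] If $A\subseteq B$ are linear spaces with $\Phi(A,A,B)=0$, then $\dim A+\dim B\le4n/3$.
\item[(b)] We have $M(v)\ne0$ for $v\neq0$, and $\operatorname{rank}M(v)\ge2$ for $0\ne v\in\Sigma$.
\item[(c)] If $\sigma(C)\ge1$, then $\sigma(C)\le2n/3-1$.
\item[(d)] If $n\ge4$, then $C$ is absolutely irreducible.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), take a basis adapted to $A\subseteq B\subseteq\Qb^n$ and give the three steps the weights $-2,1,4$. Their sum is $4n-3\dim A-3\dim B$.

If (b) fails, there is $0\ne v\in\Sigma$ with $\operatorname{rank}M(v)\le1$. Take $e_1=v$ and $e_2,\ldots,e_{n-1}$ in $\ker M(v)$. The weights $(-2,0,\ldots,0,1)$ then contradict semistability.

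For (c), let $T$ be the tangent space at a general point $s$ of a largest component of $\Sigma$. Then $s\in T\subseteq\ker M(s)$, so $\Phi(T,T,T)=0$ by Lemma \ref{rank}. Use the weights $-4,-1,2$ on $\langle s\rangle\subseteq T\subseteq\Qb^n$, whose sum is $2n-3\sigma(C)-3$.

Finally, a reducible cubic vanishes on a hyperplane, and (a) forbids this when $n\ge4$.
\end{proof}

For anisotropic forms over $\Q$, part (c) is \cite[Theorem 1.3]{BBGW}.

\section{Exponential sums for mildly singular cubic forms}

We prove Theorem \ref{ten} by contradiction. An anisotropic cubic form remains anisotropic over a quadratic extension, by the chord construction, so we may adjoin $\sqrt{-1}$. Accordingly, in this section and the next, $K$ is totally imaginary of degree $D$, with ring of integers $\OO$ and different $\fD$. The form $F\in\OO[X_1,\ldots,X_{10}]$ is anisotropic over $K$ and has $\sigma(F)\le2$. The symbols $\Phi$, $M$, $\Sigma$ refer to $F$. Implied constants may depend on $K$, $F$ and $\eps$, and the value of $\eps>0$ may change from line to line.

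\subsection*{Geometric input}
By Lemmas \ref{kempf} and \ref{flag}, the form $F$ is semistable and $Z=\{F=0\}$ is irreducible. For $c\ne0$, the singular locus of the section $c\cdot x=0$ is
\[
\Sigma_c=\{x:c\cdot x=0,\ \nabla F(x)\in\langle c\rangle\}.
\]
Let $\VV_j$ consist of $0$ and the $c$ with $\dim\Sigma_c\ge j$. By semicontinuity of fibre dimension, $\VV_j$ is cut out by finitely many forms over $\OO$, which also define the corresponding set modulo each prime.

\begin{lemma}\label{geom}
\begin{itemize}
\item[(a)] The determinant of $M$ does not vanish identically on $Z$.
\item[(b)] We have $\dim\Sigma_c\le3$ for $c\neq0$, and $\dim\{(x,y):M(x)y=0\}\le11$.
\item[(c)] We have $\dim\VV_3\le6$. The sets $\VV_2(K)$ and $\VV_3(K)$ lie in varieties of dimension at most $7$ and $5$, respectively.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Suppose the contrary. Let $x\in Z$ be general and $0\ne v\in\ker M(x)$. Lemma \ref{rank} gives $\nabla F(v)=\mu\nabla F(x)$ for some $\mu$, so that
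\[
\nabla F(x\pm\lambda v)=(1+\lambda^2\mu)\nabla F(x).
\]
If $\mu\ne0$, then $x\in\Sigma+\Sigma$, which has dimension at most $4$. Hence $v\in\Sigma$. Since $M(v)x=0$ and $\dim\PP(\Sigma)\le1$, there is $0\ne v\in\Sigma$ with $\dim(Z\cap\ker M(v))\ge8$. By Lemma \ref{flag}(b) this kernel has dimension $8$, so it lies in $Z$. This contradicts Lemma \ref{flag}(a).

(b) If $c_i\ne0$, the single equation $\partial F/\partial x_i=0$ cuts the cone $\{x:\nabla F(x)\in\langle c\rangle\}$ down to $\Sigma$. So this cone has dimension at most $3$, and all fibres of $\nabla F$ have dimension at most $2$. Now $M(x)y=0$ is equivalent to $\nabla F(x+y)=\nabla F(x-y)$. By (a), the fibre of $\nabla F$ through $x+y$ is finite when $x+y$ lies outside some hypersurface. The dimension is therefore at most $\max(10,9+2)$.

(c) Let $j\in\{2,3\}$. If $\Sigma_c$ has a component of dimension at least $j$ not contained in $\Sigma$, then the fibre of $\nabla F|_Z$ over $c$ has dimension at least $j-1$. This map is generically finite by (a), so such $c$ lie in a variety of dimension at most $8-(j-1)$. In particular $\dim\VV_3\le6$.

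Every other $c\in\VV_2$ annihilates a two-dimensional component of $\Sigma$. So does every non-zero $c\in\VV_3$, as one sees by cutting $\Sigma_c$ with $\partial F/\partial x_i=0$. If $c$ is $K$-rational, it annihilates the span $U$ of the conjugates of that component. Now $F|_U$ is anisotropic over $K$ and $\sigma(F|_U)\ge2$, so $\dim U\ge5$ by Lemma \ref{flag}(c). There are only finitely many such $U$, and (c) follows.
\end{proof}

\subsection*{Boxes and characters}
The norm of an ideal $\fb,\fg,\fm,\fp,\fq,\fr,\fs$ is denoted by the corresponding italic letter. Write $K_\infty=\prod_v\mathbb C$, the product being over the infinite places, and normalise its measure so that $\OO$ has covolume $1$. Put $e(z)=\exp(2\pi i\operatorname{Tr}z)$ and $\|z\|=\max_v|z_v|^D$. For a vector we take the maximum over its coordinates.

We use the standard fact that a coset of a fractional ideal $\fa$ has
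\begin{equation}\label{box}
\ll1+(\Nm\fa)^{-1}\textstyle\prod_vt_v^2
\end{equation}
elements in the box $|z_v|\le t_v$. If $\prod t_v^2<\Nm\fa$, the box contains no non-zero element of $\fa$.

\begin{lemma}\label{dual}
Let $\fm$ be a non-zero ideal of $\OO$.
\begin{itemize}
\item[(a)] Given $t_v>0$, there are $\mu\in K^\times$ and a primitive additive character $\psi$ of $\OO/\fm$ with the following property. If $\xi\in(\fm\fD)^{-1}$ and $|\xi_v|\le t_v$ for all $v$, then $h=\mu\xi$ lies in $\OO$, satisfies $\|h\|\ll m^{1+\eps}\prod t_v^2$, and $e(\xi z)=\psi(hz)$ for all $z\in\OO$.
\item[(b)] Given $Y\ge1$, there is a primitive $\psi$ such that every function $f\ge0$ on $(\OO/\fm)^{10}$ satisfies
\[
\sum_{\|z\|\le Y}f(z)\ll Y^{10}\sum_{\|h\|\ll m^{1+\eps}/Y}|\hat f(h)|,\qquad \hat f(h)=m^{-10}\sum_{z\bmod\fm}f(z)\psi(h\cdot z).
\]
\end{itemize}
\end{lemma}

\begin{proof}
By the prime ideal theorem for ideal classes, there is $\fa$ coprime to $\fm$ such that $\Nm\fa\ll m^\eps$ and $\fa\fm\fD=(\mu)$ is principal. After multiplying $\mu$ by a unit, the numbers $|\mu_v|t_v$ all have the same order of magnitude. Choose $\alpha\in\fa$ with $\alpha\equiv1\bmod\fm$, and put $\psi(z)=e(\alpha z/\mu)$. This gives (a).

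For (b), majorise the box by a dilate of a non-negative Schwartz function whose Fourier transform has compact support. Then apply Poisson summation, and (a) with $t_v\asymp Y^{-1/D}$.
\end{proof}

For $c\in\OO^{10}$ and a primitive character $\psi$ modulo $\fq$, set
\[
S_\fq(c)=\sum_{a\in(\OO/\fq)^\times}\ \sum_{x\bmod\fq}\psi(aF(x)+c\cdot x),\qquad T_\fq(c)=q^{-6}|S_\fq(c)|.
\]
By homogeneity $S_\fq(c)$ does not depend on $\psi$, and hence it is multiplicative in $\fq$.

\subsection*{Prime moduli}
Part (b) of the next lemma is a generic square-root estimate in the spirit of Fouvry and Katz \cite{FK}.

\begin{lemma}\label{primes}
\begin{itemize}
\item[(a)] We always have $T_\fp(c)\ll p$. Moreover, $T_\fp(c)\ll p^{1/2}$ if $c\bmod\fp\notin\VV_3$, and $T_\fp(c)\ll1$ if $c\bmod\fp\notin\VV_2$.
\item[(b)] There is a set $\EE\subset\OO^{10}$, contained in a hypersurface and having $O(V^{17/2+\eps})$ elements with $\|c\|\le V$, with the following property. For each $c\notin\EE$ there is a non-zero $\Delta_c\in\OO$ with $\|\Delta_c\|\ll\|c\|^{O(1)}$ such that
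\[
T_\fp(c)\ll p^{-1/2}\quad\text{and}\quad T_{\fp^l}(c)=0\qquad(\fp\nmid\Delta_c,\ l\ge2).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Finitely many primes may be ignored. We thus assume that $\fp\nmid6$ and that $F\bmod\fp$ has $\sigma\le2$, whence $\dim\Sigma_c\le3$ modulo $\fp$ as before. Let $\F$ be a finite extension of $\OO/\fp$ with a non-trivial additive character $\psi$, and let $Z_c$ be the section of $Z$ by $c\cdot x=0$. Summing over scalar multiples gives
\begin{equation}\label{trace}
t(c):=\sum_{x\in Z(\F)}\psi(c\cdot x)=1+|\F|\,\#\PP(Z_c)(\F)-\#\PP(Z)(\F).
\end{equation}
For $\F=\OO/\fp$ we have $S_\fp(c)=p\,t(c)$ if $c\not\equiv0$, and $S_\fp(0)=p\,t(0)-p^{10}$.

By Hooley and Katz \cite{Hoo}, a projective cubic hypersurface of dimension $d$ over $\F$, with singular locus of dimension $d'\ge-1$, has $\#\PP^d(\F)+O(|\F|^{(d+d'+1)/2})$ points. Hence $S_\fp(0)\ll p^7$, and $S_\fp(c)\ll p^{(11+\dim\Sigma_c)/2}+p^6$ for $c\not\equiv0$. This proves (a).

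For (b), let $\Lambda$ be either the whole space or a $K$-rational hyperplane. We claim that there is a form $\Delta_\Lambda$ over $\OO$, not identically zero on $\Lambda$, such that
\begin{equation}\label{generic}
T_\fp(c)\ll p^{-1/2}\qquad(c\in\Lambda\cap\OO^{10},\ \fp\nmid\Delta_\Lambda(c)).
\end{equation}
Since $F$ is anisotropic, a coset of $\Lambda^\perp$ contains at most three zeros of $F$, and this remains true modulo almost all $\fp$. Parseval's identity therefore gives
\begin{equation}\label{pars}
\sum_{c\in\Lambda(\F)}|t(c)|^2\ll|\F|^{\dim\Lambda+9}.
\end{equation}
Now spread $\Lambda$ out over $\OO$, inverting a suitable integer. The $\ell$-adic cohomology sheaves of the family $\PP(Z_c)$ are constructible, so they are lisse on a non-empty open subscheme $\mathcal U=\{\Delta_\Lambda\ne0\}$, which we take to avoid $c=0$. By \eqref{trace}, on $\mathcal U\bmod\fp$ the function $t$ is an integral combination of trace functions of distinct irreducible lisse sheaves. Their total rank, counted with multiplicity, is bounded independently of $\fp$, and they are pure by Deligne \cite{Del}.

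Let $w$ be the largest weight that occurs with a non-zero coefficient. The orthogonality relations for pure sheaves, which also follow from \cite{Del}, show that
\[
|\F|^{-\dim\Lambda-w}\sum_{c\in\mathcal U(\F)}|t(c)|^2
\]
has a positive mean value as the degree of $\F$ varies, namely the sum of the squares of the coefficients in weight $w$. Thus $w\le9$ by \eqref{pars}, and $t(c)\ll p^{9/2}$ on $\mathcal U(\OO/\fp)$. As $t$ is invariant under scaling, we may replace $\Delta_\Lambda$ by its leading form on $\Lambda$. This proves \eqref{generic}.

Next, the closure of $\nabla F(Z)$ is a hypersurface by Lemma \ref{geom}(a). Let $F^*$ be the irreducible form defining it, scaled so that $F^*$ is integral and $F\mid F^*(\nabla F)$ over $\OO$. It is not linear, since otherwise $M(v)=0$ for some $v\ne0$. Let $l\ge2$. Shifting $a$ and $x$ by elements of $\fp^{l-1}$ shows that $S_{\fp^l}(c)=0$ unless $F(x)\equiv0$ and $a\nabla F(x)+c\equiv0\bmod\fp$ for some $a$ and $x$. In that case $\fp\mid F^*(c)$.

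Let $\Delta$ be the form in \eqref{generic} for the whole space. Define $\EE$ to consist of the zeros of $F^*$, the zeros of the non-linear $K$-irreducible factors of $\Delta$, and the zeros of $\Delta_\Lambda$ on $\Lambda$ for each $K$-rational hyperplane $\Lambda\subseteq\{\Delta=0\}$. The last kind number $O(V^8)$. A general linear projection to $K^9$ is finite on the zeros of a non-linear $K$-irreducible form and maps them to a thin set. By the Cohen--Serre bound \cite[\S13.1]{Ser}, a thin set has $O(V^{17/2+\eps})$ integral points with $\|\cdot\|\ll V$. This bounds $\EE$. For $c\notin\EE$ we take $\Delta_c$ to be $F^*(c)\Delta(c)$ or $F^*(c)\Delta_\Lambda(c)$, as appropriate.
\end{proof}

\subsection*{Square-full moduli}

\begin{lemma}\label{full}
Let $\fr=\fb^2\fs$, where $\fs$ is square-free and divides $\fb$. For $V\ge1$ we have
\begin{equation}\label{L2}
\sum_{\|c\|\le V}T_\fr(c)^2\ll r^\eps(V^{10}+r^{20/3}).
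\end{equation}
Uniformly in $c_0\in\OO^{10}$ and in $\lambda\in\OO$ coprime to $\fr$, we have
\begin{equation}\label{cell}
\sum_{\|z\|\ll r^{1/3}}T_\fr(c_0+\lambda z)\ll r^{10/3+\eps}s^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\nu_\fm(h)$ be the number of $y\bmod\fm$ with $M(h)y\equiv0$. We first show that
\begin{equation}\label{dav}
\sum_{\|h\|\le H}\big(m^{-10}\nu_\fm(h)\big)^{1/2}\ll(1+H^3/m)^5\qquad(H\ge1).
\end{equation}
The Zariski closure of $\{h\in K^{10}:\operatorname{rank}M(h)=\rho\}$ has dimension at most $\rho$. Otherwise its tangent space at one of these points $h$ would meet $\ker M(h)$ in a non-zero $K$-rational vector, which would be a zero of $F$ by Lemma \ref{rank}. Thus $O(H^\rho)$ vectors in \eqref{dav} have rank $\rho$. For each of them $M(h)$ has a non-zero minor of order $\rho$ and norm $O(H^\rho)$, so $\nu_\fm(h)\ll m^{10-\rho}H^\rho$. Summing over $\rho$ gives \eqref{dav}.

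For \eqref{L2}, fix $a$ and apply Lemma \ref{dual}(b) with $Y=\max(V,r^{2/3})$ to
\[
f(c)=r^{-10}\Big|\sum_{x\bmod\fr}\psi(aF(x)+c\cdot x)\Big|^2.
\]
Here $\hat f(h)=r^{-10}\sum_x\psi(aF(x)-aF(x+h))$, and differencing once gives $|\hat f(h)|^2\le r^{-10}\nu_\fr(h)$. Now use \eqref{dav} with $H\ll r^{1/3+\eps}$, and Cauchy's inequality in $a$.

For \eqref{cell}, again fix $a$. Shifting $x$ by elements of $\fb\fs$ restricts the sum over $x$ to $a\nabla F(x)+c\equiv0\bmod\fb$. On such a class $x\equiv y\bmod\fb$ the cubic term of the Taylor expansion vanishes, because $\fr\mid\fb^3$. The class therefore contributes $b^{10}$ times a quadratic sum modulo $\fs$ with Hessian $aM(y)$. Hence
\[
\Big|\sum_{x\bmod\fr}\psi(aF(x)+c\cdot x)\Big|\le r^5\sum_{\substack{y\bmod\fb\\ a\nabla F(y)+c\equiv0}}\nu_\fs(y)^{1/2}.
\]
Let $f(z)$ be the last sum at $c=c_0+\lambda z$, viewed as a function modulo $\fb$. For some primitive character $\psi'$ modulo $\fb$ we have
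\[
|\hat f(h)|=b^{-10}\Big|\sum_{y\bmod\fb}\nu_\fs(y)^{1/2}\psi'(h\cdot\nabla F(y))\Big|.
\]
Apply Cauchy's inequality over the classes of $y$ modulo $\fs$, and difference within each class. Lemma \ref{geom}(b) gives $\sum_{y\bmod\fs}\nu_\fs(y)\ll s^{11+\eps}$, so
\[
|\hat f(h)|^2\ll b^{-20}\cdot s^{11+\eps}\cdot b^{10}\nu_{\fb/\fs}(h)=s^{1+\eps}(b/s)^{-10}\nu_{\fb/\fs}(h).
\]
Since $b/r^{1/3}=(b/s)^{1/3}$, the bound \eqref{cell} follows from Lemma \ref{dual}(b) and \eqref{dav} on summing over $a$.
\end{proof}

\subsection*{The mean value}

\begin{lemma}\label{key}
For $V\ge1$ we have
\[
\sum_{0<\|c\|\le V}\ \sum_{q\le V^3}T_\fq(c)\ll V^{12-1/36+\eps}.
\]
\end{lemma}

\begin{proof}
Factor $\fq$ into coprime square-free and square-full parts. By a dyadic decomposition we may suppose that the square-full part $\fr$ satisfies $Y^3\le r<8Y^3$, where $1\le Y\le V$. Put $L=V/Y$. It suffices to bound $\sum_cU(c)R(c)$, where
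\[
U(c)=\sum_{\substack{m\le L^3\\ \fm\text{ square-free}}}T_\fm(c),\qquad R(c)=\sum_\fr T_\fr(c).
\]
There are $O(Y^{3/2})$ ideals $\fr$. Each is $\fs^3$ times a square, so $\sum_\fr s^{1/2}\ll Y^{3/2+\eps}$. Thus \eqref{cell} gives
\begin{equation}\label{Rpoint}
R(c)\ll V^\eps Y^{23/2}.
\end{equation}
Moreover, for any fixed variety $\mathcal W$ of dimension $d$ we have
\begin{equation}\label{Rvar}
\sum_{c\in\mathcal W,\ \|c\|\le V}R(c)\ll V^\eps L^dY^{23/2}.
\end{equation}
Indeed, for each $\fr$ choose a principal prime $(\lambda)\nmid\fr$ with $L\le\Nm\lambda\ll LV^\eps$ and with all $|\lambda_v|$ of the same order. The integral points of $\mathcal W$ occupy $O((\Nm\lambda)^d)$ classes modulo $\lambda$, and \eqref{cell} applies to each class.

We say that $c$ has type $j=3$, $2$, $1$ or $0$ according as it lies in $\VV_3$, in $\VV_2\setminus\VV_3$, in $\EE\setminus\VV_2$, or in none of these. By Lemma \ref{primes} we have $T_\fp(c)\ll p^{(j-1)/2}$ except for the primes dividing a non-zero element of norm $O(V^{O(1)})$. That element has $O(V^\eps)$ ideal divisors. At an exceptional prime we have $T_\fp(c)\ll p^{1/2}$, unless $c\bmod\fp\in\VV_3$, in which case $T_\fp(c)\ll p$. It follows that
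\begin{equation}\label{U}
U(c)\ll V^\eps L^{3(j+1)/2}\quad(j\ge1),\qquad U(c)\ll V^\eps L^{3/2}g(c)^{1/2}\quad(j=0).
\end{equation}
Here $g(c)$ is the largest norm, not exceeding $L^3$, of a square-free ideal $\fg$ such that $c\bmod\fp\in\VV_3$ for all $\fp\mid\fg$.

We now omit factors $V^\eps$. By Lemma \ref{geom}(c) and \eqref{Rvar}, types $3$ and $2$ contribute
\[
\ll(L^6L^5+L^{9/2}L^7)Y^{23/2}\ll V^{23/2}.
\]
By Lemma \ref{primes}(b), \eqref{Rpoint} and \eqref{Rvar}, type $1$ contributes
\[
\ll L^3\min(L^9,V^{17/2})Y^{23/2}=\min(V^{12}Y^{-1/2},V^{23/2}Y^{17/2})\le V^{12-1/36}.
\]
By \eqref{Rvar} with $d=10$, the vectors of type $0$ with $g(c)\le V^{17/18}$ contribute $O(V^{23/2+17/36})$, which is the same bound.

There remains the set $\mathcal B$ of vectors of type $0$ with $g(c)>V^{17/18}$. If it is non-empty, then $L^3>V^{17/18}$ and so $Y<V^{37/54}$. We count $\mathcal B$ by the geometric sieve, as in \cite[Section 2]{BBGW}. Since $\dim\VV_3\le6$, after a linear change of variables there are polynomials $f_i(c_1,\ldots,c_6,c_i)$ over $\OO$, for $7\le i\le10$, which vanish on $\VV_3$ modulo every prime and have constant non-zero leading coefficient in $c_i$. They have $O(V^6)$ common zeros with $\|c\|\ll V$. If some $f_i(c)\ne0$, fix the seven coordinates that occur in $f_i$. There are then $O(V^\eps)$ choices for $\fg\mid f_i(c)$, and by \eqref{box} there are $O(V^\eps(1+V/g))$ choices for each other coordinate. Hence $\#\mathcal B\ll V^{7+1/6}$.

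For $c\in\mathcal B$, only the $O(V^\eps)$ ideals $\fr$ composed of primes dividing $\Delta_c$ contribute to $R(c)$. Therefore \eqref{L2} gives
\[
\sum_{c\in\mathcal B}R(c)^2\ll\sum_\fr\sum_{\|c\|\le V}T_\fr(c)^2\ll Y^{3/2}(V^{10}+Y^{20}).
\]
Since $U(c)\ll L^3$ by \eqref{U}, Cauchy's inequality shows that $\mathcal B$ contributes
\[
\ll L^3V^{43/12}Y^{3/4}(V^5+Y^{10})\le V^{79/12}(V^5+Y^{31/4})\ll V^{12-23/216}.
\]
This completes the proof.
\end{proof}

\section{Cubic forms in ten variables}

We now prove Theorem \ref{ten}, using the divisor-switching identity of Duke, Friedlander and Iwaniec \cite{DFI}. A version over number fields is given in \cite{BV}. We need one in the shape used over $\Q$ by Marmon and Vishe \cite{MV}, and include a proof.

Let $\rho_\fq(\alpha)$ be the sum of $\psi(\alpha)$ over the primitive additive characters $\psi$ modulo $\fq$. For $\theta\in K_\infty$ put $\Theta_v=1+|\theta_v|$ and $\Theta=\prod_v\Theta_v^2$.

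\begin{lemma}\label{delta}
For $Q\ge1$ there are a number $\kappa_Q$, with $\kappa_Q\sim Q^{2D}$ as $Q\to\infty$, and functions $\omega_\fq$ on $K_\infty$, vanishing unless $q\ll Q^D$, such that
\[
\kappa_Q\mathbf 1_{\alpha=0}=\sum_\fq\rho_\fq(\alpha)\int_{K_\infty}\omega_\fq(\theta)e(\theta\alpha/Q^2)\,d\theta\qquad(\alpha\in\OO).
\]
With $\tau=q\Theta/Q^D$, we have $\omega_\fq(\theta)=1+O(\tau)$ and $\omega_\fq(\theta)\ll_A(1+\tau)^{-A}$ for every $A>0$.
\end{lemma}

\begin{proof}
Take smooth compactly supported functions $f_1,f_2$ on $K_\infty$ with $f_1(0)=0$, $\int f_1=1$ and $f_2(0)=1$. Put $G(u,t)=f_1(u)f_2(t)-f_1(t)f_2(u)$, and consider
\[
\sum_{0\ne\beta\in\OO,\ \beta\mid\alpha}G\Big(\frac\beta Q,\frac{\alpha}{\beta Q}\Big).
\]
For $\alpha\ne0$ this vanishes by antisymmetry. For $\alpha=0$ it equals $\sum_\beta f_1(\beta/Q)\sim Q^D$. Insert $\mathbf 1_{\beta\mid\alpha}=(\Nm\beta)^{-1}\sum_{\fq\mid\beta}\rho_\fq(\alpha)$, multiply by $Q^D$, and apply Fourier inversion in $\alpha/Q^2$. This gives the identity, with
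\[
\omega_\fq(\theta)=\sum_{0\ne\beta\in\fq}G_\theta(\beta/Q),\qquad G_\theta(u)=\int G(u,t)e(-\theta ut)\,dt.
\]
As a function of $(\Theta_vu_v)_v$, the function $G_\theta$ is bounded in Schwartz space uniformly in $\theta$. For $\tau\ge1$, the bound $\omega_\fq(\theta)\ll\tau^{-A}$ thus follows from \eqref{box} and the sentence after it.

For $\tau\le1$, add and subtract the term $G_\theta(0)=-1$ and apply Poisson summation over $\fq$. The zero frequency is a multiple of $\iint G(u,t)e(-\theta ut)\,du\,dt$, which vanishes by antisymmetry. The other frequencies lie in $(\fq\fD)^{-1}$ and are weighted by a function decaying rapidly outside the box with sides $\Theta_v/Q$. They contribute $O(\tau^A)$, so $\omega_\fq(\theta)=1+O(\tau^A)$.
\end{proof}

By Lemma \ref{geom}(a), at each infinite place $v$ there is a zero of $F$ with $\det M\ne0$. Such a zero is non-singular. Let $w_v\ge0$ be a smooth function, positive at that zero and supported in a small neighbourhood of it. Put $w=\prod_vw_v$ and
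\[
I(\theta,\eta)=\int_{K_\infty^{10}}w(x)e(\theta F(x)-\eta\cdot x)\,dx.
\]
This is a product of integrals over $\mathbb C^{10}$ whose phases have non-degenerate Hessian when $\theta_v\neq0$. Stationary phase, together with integration by parts when $|\eta_v|/\Theta_v$ is large, gives
\begin{equation}\label{I}
I(\theta,\eta)\ll_A\Theta^{-5}\prod_v(1+|\eta_v|/\Theta_v)^{-A}.
\end{equation}

Let $B\to\infty$, and put $P=B^D$ and $Q=B^{3/2}$. Since $F$ is anisotropic and $w(0)=0$, the sum of $w(x/B)$ over the zeros $x\in\OO^{10}$ of $F$ vanishes. Lemma \ref{delta} and Poisson summation turn this into
\begin{equation}\label{zero}
0=\sum_\fq q^{-10}\int\omega_\fq(\theta)\sum_{\xi}\Big(\sum_{x\bmod\fq}\rho_\fq(F(x))e(\xi\cdot x)\Big)I(\theta,B\xi)\,d\theta,
\end{equation}
where the coordinates of $\xi$ run over $(\fq\fD)^{-1}$.

Consider first $\xi=0$. We have $p^{-10}S_\fp(0)\ll p^{-3}$ by Lemma \ref{primes}(a), and $r^{-10}S_\fr(0)\ll r^{-2/3+\eps}$ for square-full $\fr$ by \eqref{L2}. So $\mathfrak S=\sum_\fq q^{-10}S_\fq(0)$ converges absolutely. By dominated convergence, the terms with $\xi=0$ tend to $\mathfrak S\mathfrak J$, where $\mathfrak J=\int I(\theta,0)\,d\theta$.

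The singular integral $\mathfrak J$ is positive by the choice of $w$. By Lewis \cite{Lew}, the form $F$ has a non-trivial zero $x$ over every $K_\fp$. If $x$ is singular, then a general line through it meets $Z$ again in a non-singular zero, because $M(x)\ne0$. Thus every Euler factor of $\mathfrak S$ is positive, and $\mathfrak S\mathfrak J>0$.

Now let $\xi\ne0$. By Lemma \ref{delta} and \eqref{I}, we may restrict to $q\Theta\le P^{3/2+\eps}$ and $|\xi_v|\le P^\eps\Theta_v/B$, with a negligible error. For given $\fq$ and $\theta$, Lemma \ref{dual}(a) maps these $\xi$ injectively to vectors $c\in\OO^{10}$ with
\[
1\le\|c\|\ll q\Theta P^{\eps-1},
\]
and it turns the sum over $x$ into $S_\fq(c)$.

Restrict $q$ and $\Theta$ to dyadic ranges around $q_0$ and $\Theta_0$. The corresponding $\theta$ have measure $O(\Theta_0^{1+\eps})$. We may assume that $P^{1-\eps}\ll q_0\Theta_0\ll P^{3/2+\eps}$, and then $\|c\|\le V$ and $q\le V^3$ for some $V\asymp(q_0\Theta_0)^{1/3}P^\eps$. By \eqref{I} and Lemma \ref{key}, this range contributes
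\[
\ll P^\eps(q_0\Theta_0)^{-4}V^{12-1/36}\ll P^{\eps-1/108}.
\]
Hence the right-hand side of \eqref{zero} tends to $\mathfrak S\mathfrak J>0$. This contradiction proves Theorem \ref{ten}.

\section{Lines under quadratic field extensions}

We begin with the proof of Theorem \ref{descent}. Suppose that $C$ vanishes on the two-dimensional space $\langle a,b\rangle\subset L^n$. The equations
\[
\Phi(x,a,a)=\Phi(x,a,b)=\Phi(x,b,b)=0
\]
impose at most six linear conditions on $x\in K^n$. Since $n-6\ge16$, they have a solution $x\ne0$ with $C(x)=0$. If $x\notin\langle a,b\rangle$, choose $0\ne y\in\langle a,b\rangle$ with $\Phi(x,x,y)=0$. Then $C$ vanishes on $\langle x,y\rangle$. In either case we have an $L$-rational line through a $K$-rational point.

We conclude as in \cite[Lemma 2.2]{W}. If this line is not defined over $K$, then together with its conjugate it spans a $K$-rational projective plane. On that plane $C$ is zero, or is the product of two conjugate linear forms and a linear form over $K$. In both cases it vanishes on a $K$-rational line. This proves Theorem \ref{descent}.

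\medskip

From now on, $k$ is the union of all finite towers of quadratic extensions of $K$. It has no quadratic extension. We examine forms that vanish on no $k$-rational line, and write $X=\{C=0\}$.

\begin{lemma}\label{hess}
Let $C$ be a cubic form over $k$ in $n\ge18$ variables which vanishes on no $k$-rational line. Then $X$ is irreducible, $X(k)$ is Zariski dense in $X$, and $\det M$ does not vanish identically on $X$.
\end{lemma}

\begin{proof}
The form is semistable by Lemma \ref{kempf}, and hence absolutely irreducible. It has a non-trivial zero $x_0\in k^n$, and $M(x_0)\ne0$. So $C(tx_0+z)$ has degree one or two in $t$ for general $z\in k^n$, and its roots lie in $k$. This gives the density.

If $\det M$ vanished on $X$, we could take a general $x\in X(k)$ and a non-zero $k$-rational $v\in\ker M(x)$. As $x$ is non-singular, $v$ is not proportional to $x$. As $v$ is tangent to $X$ at $x$, Lemma \ref{rank} gives $C(v)=0$. Then $C$ would vanish on $\langle x,v\rangle$.
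\end{proof}

The next proof uses secant varieties and entry loci, in the manner of Zak \cite{Zak}.

\begin{lemma}\label{twelve}
Let $C$ be a cubic form over $k$ in $22$ variables which vanishes on no $k$-rational line. Then $\sigma(C)\le12$.
\end{lemma}

\begin{proof}
Lemma \ref{flag}(c) gives $\sigma(C)\le13$. Suppose that $S$ is a component of $\Sigma$ of dimension $13$. Let $J\subseteq X$ be the closure of $S+S$, and put $d=\dim J$. Take a general point $y\in J$, with tangent space $T$, and put $\varphi=\Phi(y,y,\cdot)$. Then $\varphi\ne0$. Otherwise the span $A$ of $S$ would satisfy $\Phi(A,A,\Qb^{22})=0$, against Lemma \ref{flag}(a).

Let $E$ be an irreducible component of $\{s\in S:y-s\in S\}$, so that $\dim E\ge26-d$. For $s\in E$ and $v=s-y/2$, the equations $\nabla C(y/2\pm v)=0$ say that
\begin{equation}\label{entry}
\Phi(y,v,\cdot)=0,\qquad\Phi(v,v,\cdot)=-\varphi/4.
\end{equation}
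By the second of these, each line through the origin contains at most two of the vectors $v$. Hence the closed cone $\widehat E$ over them is irreducible of dimension at least $27-d$.

Let $N\subseteq\ker M(y)$ be the linear span of $\widehat E$, and put
\[
A=N\oplus\langle y\rangle,\qquad B=\{z\in\ker\varphi:\Phi(N,N,z)=0\}.
\]
Then $\Phi(A,A,B)=0$. We have $A\subseteq T$, because $J$ contains $\langle s,y-s\rangle$ for each $s\in E$. We also have $T\subseteq B$, by Lemma \ref{rank} and the inclusion $J\subseteq X$. So Lemma \ref{flag}(a) gives
\begin{equation}\label{28}
\dim N+\dim B\le28,
\end{equation}
and in particular $\dim N\le28-d$.

For $z\in\ker\varphi$, the quadratic form $\Phi(\cdot,\cdot,z)$ vanishes on $\widehat E$ by \eqref{entry}. If $\dim N=27-d$, then $\widehat E=N$, so $B=\ker\varphi$ has dimension $21$. If $\dim N=28-d$, then $\widehat E$ is either $N$ or an irreducible hypersurface spanning $N$. The quadratic forms on $N$ that vanish on it then form a space of dimension at most one, so $\dim B\ge20$. In both cases \eqref{28} yields $d\ge20$. Since $\det M$ vanishes on $J$, Lemma \ref{hess} shows that $J\ne X$. Thus $d=20$, and $J$ is a divisor on $X$.

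We claim that $\det M|_X$ vanishes to order at least $8$ along $J$. Consider a curve $y+tz+O(t^2)$ on $X$ transverse to $J$, and note that $z\in\ker\varphi$. If $\dim N=8$, the claim is clear because $N\subseteq\ker M(y)$. If $\dim N=7$, then $z\in B$. In a basis adapted to $N$, the Hessian along the curve has the shape
\[
\begin{pmatrix}O(t^2)&O(t)\\O(t)&O(1)\end{pmatrix},
\]
so its determinant is $O(t^{14})$.

By Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA}, a local complete intersection ring that is regular in codimension at most three is factorial. As $\Sigma$ has codimension $8$ in $X$, this applies at the vertex of $X$. Hence the ideal of $J$ in the homogeneous coordinate ring of $X$ is generated by a form $G$. If $J$ has $h$ conjugates over $k$, the claim and Lemma \ref{hess} give $8h\deg G\le22$. Since $k$ has no quadratic extension, it follows that $h=1$ and $\deg G\le2$.

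The span $U$ of $J$ is therefore defined over $k$. A linear or quadratic form that vanishes on $S+S$ vanishes on $U$, so $\dim U\le21$. We cannot have $U=J$, by Lemma \ref{flag}(a), so $\dim U=21$. By Lemma \ref{hess}, the zero set of $C|_U$ is irreducible, and hence it equals $J$. But the Hessian of $C|_U$ at the general point $y\in J$ has $N\subseteq U$ in its kernel. This contradicts Lemma \ref{hess}.
\end{proof}

\section{Proof of the main result}

To prove Theorem \ref{main} we may take $n=22$. By repeated use of Theorem \ref{descent}, it is enough to find a $k$-rational line. Suppose that there is none.

By Lemmas \ref{hess} and \ref{twelve}, we can choose $x\in X(k)$ with the following properties:
\begin{enumerate}
\item the quadratic form $Q=\Phi(x,\cdot,\cdot)$ is non-singular;
\item the fibre of $\nabla C|_X$ through $x$ is finite;
\item the hyperplane $x^\perp=\ker\Phi(x,x,\cdot)$ satisfies $\dim(\Sigma\cap x^\perp)\le11$.
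\end{enumerate}
Indeed, (1) and (2) hold for general $x$ because $\det M\not\equiv0$ on $X$. For (3), note that if $s\ne0$, then $\Phi(\cdot,\cdot,s)$ is a non-zero quadratic form and so does not vanish on $X$. Apply this to a point $s$ on each positive-dimensional component of $\Sigma$.

Write $x^\perp=\langle x\rangle\oplus H$ with $H$ defined over $k$. Then $Q$ is non-singular on the $20$-dimensional space $H$. Let $Y=\{y\in H:Q(y)=C(y)=0\}$, and let $Y_0$ be the subset on which the differentials of $Q|_H$ and $C|_H$ are linearly dependent.

If $0\ne y\in Y_0$, then $\Phi(y,y,\cdot)+2\lambda\Phi(x,y,\cdot)$ vanishes on $H$ for some $\lambda$. Put $y'=y+\lambda x\in X\cap x^\perp$. Then $\nabla C(y')$ vanishes on $H$ and on $x$, so it is a multiple of $\nabla C(x)$. Either $y'\in\Sigma\cap x^\perp$, or by (2) it lies on one of finitely many lines through the origin. By (3), we conclude that $\dim Y_0\le11$.

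Since every element of $k$ is a square, $Q$ vanishes on a ten-dimensional $k$-rational subspace $W_0$ of $H$. The group $\mathrm{SO}(Q|_H)$ acts transitively on the $18$-dimensional projective quadric in $\PP(H)$, and its $k$-points are Zariski dense by Cayley's parametrisation. In characteristic zero, Kleiman's theorem \cite{Kle} states that a general translate of one subvariety of a homogeneous space meets another properly, and transversally if both are smooth. Hence there is a $k$-rational translate $W$ of $W_0$ such that $\PP(W)$ is transverse to $\PP(Y\setminus Y_0)$ in the quadric and
\[
\dim\big(\PP(W)\cap\PP(Y_0)\big)\le9+10-18=1.
\]
By transversality every singular point of $C|_W$ lies in $Y_0$. Thus $\sigma(C|_W)\le2$.

The space $W$ is defined over a number field between $K$ and $k$. By Theorem \ref{ten} there is a non-zero $k$-rational $y\in W$ with $C(y)=0$. We also have $\Phi(x,x,y)=\Phi(x,y,y)=0$, so $C$ vanishes on the $k$-rational line spanned by $x$ and $y$. This contradiction proves Theorem \ref{main}.

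\section{Sharpness}

The number ten in Theorem \ref{ten} is best possible for every $K$, by a classical example. Take a prime $\fp$, an element $\pi\in\fp\setminus\fp^2$, and a ternary cubic form $f$ over $\OO$ that is anisotropic modulo $\fp$. Then
\[
F_0=f(X_1,X_2,X_3)+\pi f(X_4,X_5,X_6)+\pi^2f(X_7,X_8,X_9)
\]
is anisotropic over $K_\fp$. The same holds for all forms close to it $\fp$-adically, and these include non-singular ones.

The same form limits Theorem \ref{main}. Consider $F_0+X_{10}^2X_{11}$. Its only $K$-rational projective zero with $X_{10}=0$ is the coordinate point $e_{11}$, and its only one with $X_{11}=0$ is $e_{10}$. A $K$-rational line on it would meet both hyperplanes, so it would be $\langle e_{10},e_{11}\rangle$, on which the form does not vanish. The least admissible number of variables in Theorem \ref{main} therefore lies between $12$ and $22$ for every $K$. Over $\Q$, non-singular examples in eleven variables are provided by \cite[Theorem 1.4]{BD}.

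\end{document}
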